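\documentclass{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assm}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tw}{\widetilde{\omega}}

\title[Splitting of Hamiltonian fibrations]{Cohomological splitting of Hamiltonian fibrations from loop rotation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

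\begin{abstract}
We prove the c-splitting conjecture of Lalonde and McDuff for monotone, Calabi--Yau and symplectically aspherical manifolds: a Hamiltonian fibration with such a fiber, over any base, has the rational cohomology of a product. For an arbitrary closed symplectic fiber, we prove the conjecture over every base with vanishing second Betti number. Both proofs count holomorphic curves equivariantly, for the Hamiltonian group on the target and for rotations of the source, and then apply Goodwillie's theorem on free loop spaces.
\end{abstract}

\maketitle

\section{Background and Results}

\subsection{A brief overview of context}
Let $(M,\omega)$ be a closed connected symplectic manifold, and let $G=\mathrm{Ham}(M,\omega)$. A \emph{Hamiltonian fibration} is a bundle
\[
M\longrightarrow P\longrightarrow B
\]
with structure group $G$ over a connected CW complex. It is \emph{c-split} if the restriction $H^*(P;\Q)\to H^*(M;\Q)$ is surjective. By the Leray--Hirsch theorem, there is then an isomorphism of $H^*(B;\Q)$-modules
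\[
H^*(P;\Q)\cong H^*(B;\Q)\otimes H^*(M;\Q).
\]
The following problem goes back to \cite{LMP99,LM03}, and is known as the c-splitting conjecture.

\begin{conj}[Lalonde--McDuff]\label{conj}
Every Hamiltonian fibration is c-split.
\end{conj}

Two classical theorems support it. It holds when $M$ has the hard Lefschetz property \cite{Bla56}, and when the structure group reduces to a compact connected Lie group \cite{Kir84}. Beyond these, the main tool has been to count holomorphic sections of $P$ over spheres in $B$. This has worked for particular bases, which are swept out by spheres in an explicit way. Our aim is to treat general bases.

\subsection{Symmetry of the source and of the target}
Our setup resembles the construction by Lee \cite{Lee23} of flat endomorphisms for the equivariant quantum connection. There the perturbation data vary over the classifying space of a product of two groups. One factor rotates the source curve, and the other acts on the target. The rotation is responsible for flatness, as in \cite{SW22}.

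We use a two-sided Borel construction with the whole circle on the source and the whole group $G$ on the target. We also take the source to be a cylinder, along which the point of $B$ may move. The parameter space is then
\begin{equation}\label{eqn:L}
\cL=S^\infty\times_{S^1}LB,
\end{equation}
where $LB$ is the free loop space. We write $t\in H^2(\cL)$ for the equivariant parameter of the rotation.

To illustrate the effect, take a Hamiltonian circle action, so that $B=BS^1$ and $H^*(B;\Q)=\Q[h]$. The generator of $\pi_1(\cL)=\Z$ gives the shift operator of \cite{BMO11}, which covers the substitution $h\mapsto h+t$. A finitely generated $\Q[h]$-module whose support is invariant under translation has no torsion, and this is c-splitting. For a general base, the place of this last observation is taken by a theorem of Goodwillie \cite{Goo85}: if $B$ is simply connected, then after inverting $t$ the cohomology of $\cL$ does not depend on $B$.

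\subsection{Main Results}
The first result concerns the fibers for which Floer theory in families of any dimension can be defined by classical transversality.

\begin{assm}\label{assm}
Every $A\in\pi_2(M)$ with $\omega(A)>0$ has $c_1(A)\ge0$.
\end{assm}

This holds if $c_1=\lambda[\omega]$ on $\pi_2(M)$ for some $\lambda\ge0$, and also if $[\omega]$ vanishes on $\pi_2(M)$.

\begin{thm}[Section \ref{sec:proof1}]\label{thm:1}
If $M$ satisfies Assumption \ref{assm}, then every Hamiltonian fibration with fiber $M$ is c-split. In particular, $H^*(EG\times_GM;\Q)$ is a free module over $H^*(BG;\Q)$.
\end{thm}

The second result has no hypothesis on the fiber.

\begin{thm}[Section \ref{sec:proof2}]\label{thm:2}
Let $M$ be any closed connected symplectic manifold. A Hamiltonian fibration with fiber $M$ is c-split if its classifying map induces zero on $H_2(-;\Q)$. In particular, Conjecture \ref{conj} holds over every base with $H_2(B;\Q)=0$, and it holds over all bases if $\pi_1(G)$ is a torsion group.
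\end{thm}

Thus the universal cover of $G$ always acts on $M$ in an equivariantly formal way, as a compact connected group does by Kirwan's theorem.

We do not prove Conjecture \ref{conj} in full. The remaining case is that of a fiber violating Assumption \ref{assm}, together with a classifying map that is nonzero on $H_2(-;\Q)$. Our argument reduces this case to a foundational statement in Floer theory; see Remark \ref{rem:virtual}.

\subsection{Related work}
For $B=S^2$, the conjecture was proved in \cite{LMP99} under a positivity assumption and in \cite{McD00} in general, using Seidel's representation \cite{Sei97}. Lalonde and McDuff \cite{LM03} extended this to spheres, coadjoint orbits and products of projective spaces, among other bases; see also \cite{Ked04}. Abouzaid, McLean and Smith \cite{AMS21} obtained an integral splitting over $S^2$. Bai, Pomerleano and Xu \cite{BPX24} treated enumeratively rationally connected bases. These results allow any fiber, and some allow finer coefficients, so they are not superseded by ours. As far as we know, the conjecture was open both for monotone fibers over a general base and for general fibers over a $2$-connected base.

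Several ingredients below are borrowed. Floer homology of families is due to Hutchings \cite{Hut08}, and we organize it simplicially as in \cite{Igu11,Par16}. For the Borel model of loop rotation, see \cite{BO17}. Actions of $\Omega G$ on quantum cohomology are studied in \cite{Sav08,Tel14,GMP23}. Goodwillie's theorem has appeared in symplectic topology in connection with Tate homology \cite{ACF16,Zha19}. Proposition \ref{prop:spheres} is a parametrized form of the argument used for projective spaces in \cite{LM03}. What is new here is the use of Goodwillie's theorem to obtain splitting over a general base.

\subsection{Methods}
We may assume that $B$ is simply connected. Each loop in $B$ has a Hamiltonian holonomy, and hence a Floer complex. These complexes form a local system of complexes on $\cL$. Over the constant loops $B\times\CP^\infty\subset\cL$, it is the local system of cochains on the fibers of $P$. So the Serre spectral sequence of $P$ receives a map from a spectral sequence over $\cL$. After inverting $t$, Goodwillie's theorem leaves no room for differentials in the latter.

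The monodromy on $\cL$ need not be unipotent, and Goodwillie's theorem sees only its unipotent part. We therefore twist by a character of $\pi_1(\cL)=\pi_2(B)$, and treat one generalized eigenspace at a time.

When $\pi_2(B)=0$, Floer theory can be avoided. Goodwillie's theorem then implies that the rational homology of $B$ is swept out by families of spheres through one point. Gromov--Witten invariants of these families suffice, and they are available for all fibers.

\subsection{Organization of the paper}
Section \ref{sec:top} contains the topological input. Section \ref{sec:floer} constructs the Floer complexes over $\cL$. Theorem \ref{thm:1} is proved in Section \ref{sec:proof1}. Theorem \ref{thm:2} is proved in Section \ref{sec:proof2}, which does not use Sections \ref{sec:floer} and \ref{sec:proof1}.

\section{Splitting and free loop spaces}\label{sec:top}
Cohomology has rational coefficients unless others are indicated.

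\subsection{Change of base}
Since $G$ is connected, $BG$ is simply connected, and the Serre spectral sequence of a Hamiltonian fibration has $E_2=H^*(B)\otimes H^*(M)$. The fibration is c-split exactly when every class in $E_2^{0,*}=H^*(M)$ is a permanent cycle. The following lemma is standard; compare \cite{LM03}.

\begin{lem}\label{lem:base}
Let $P\to B$ be a Hamiltonian fibration, and $f:B'\to B$ a map with $B'$ connected.
\begin{enumerate}
\item If $P$ is c-split, so is $f^*P$.
\item If $f^*P$ is c-split and $f^*:H^*(B)\to H^*(B')$ is injective, then $P$ is c-split.
\item If $P$ is not c-split, then its pullback to some closed connected oriented manifold is not c-split.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is clear. Suppose that $P$ is not c-split, and let $d_r$ be the first nonzero differential. By multiplicativity, its restriction
\[
d_r:H^*(M)\longrightarrow H^r(B)\otimes H^{*-r+1}(M)
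\]
to the fiber column is nonzero. Let $\theta\in H^r(B)$ be a nonzero matrix coefficient. By naturality and multiplicativity, the differentials $d_j$ of $f^*P$ vanish for $j<r$, and $f^*\theta$ is a matrix coefficient of its differential $d_r$. So $f^*P$ is not c-split whenever $f^*\theta\ne0$. This gives (2). By Thom's theorem, $\theta$ evaluates nontrivially on some closed connected oriented $r$-manifold mapping to $B$, which gives (3).
\end{proof}

\subsection{Localized cohomology of the loop space}
Let $B$ be a simply connected space of finite type, with base point $b_0$. Write $S_z\subset S^\infty$ for the circle over $z\in\CP^\infty$. A point of the space $\cL$ in \eqref{eqn:L} is a pair $(z,\gamma)$ with $\gamma:S_z\to B$. The constant loops, and the constant loop at $b_0$, give subspaces
\begin{equation}\label{eqn:sub}
\CP^\infty\subset B\times\CP^\infty\subset\cL.
\end{equation}
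The fibrations $\Omega B\to LB\to B$ and $LB\to\cL\to\CP^\infty$ have sections. Hence
\[
\pi_1(\cL)=\pi_1(\Omega B)=\pi_2(B),
\]
which is abelian. We use the following case of \cite[\S V.3]{Goo85}, stated dually in cohomology.

\begin{thm}[Goodwillie]\label{thm:goodwillie}
For $B$ simply connected of finite type, restriction gives an isomorphism
\[
H^*(\cL)[t^{-1}]\cong H^*(\CP^\infty)[t^{-1}]=\Q[t^{\pm1}].
\]
\end{thm}

Here $t$ is inverted in the algebraic sense, without completion. We need a version with local coefficients.

\begin{lem}\label{lem:local}
Let $\Lambda$ be an algebraically closed field of characteristic zero. Let $\mathcal V$ be a local system of finite-dimensional $\Lambda$-vector spaces on $\cL$, with stalk $V$ along $\CP^\infty$. Let $V_1\subset V$ be the largest subspace on which $\pi_1(\cL)$ acts unipotently. Then the restriction
\[
H^*(\cL;\mathcal V)[t^{-1}]\longrightarrow V[t^{\pm1}]
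\]
is injective, with image $V_1[t^{\pm1}]$.
\end{lem}

\begin{proof}
As $\pi_1(\cL)$ is abelian, $\mathcal V$ is a direct sum of generalized eigenspaces $\mathcal V_\rho$, indexed by characters $\rho:\pi_1(\cL)\to\Lambda^\times$. Each $\mathcal V_\rho$ is an iterated extension of the rank one local system $\Lambda_\rho$. For $\rho=1$, restriction is an isomorphism by Theorem \ref{thm:goodwillie} and the five lemma.

It remains to show that $H^*(\cL;\Lambda_\rho)=0$ for $\rho\neq1$. Choose $g\in\pi_1(\Omega B)$ with $\rho(g)\ne1$. The space $\Omega B$ is equivalent to a connected topological group, and translation by a loop representing $g$ is a homotopy from its identity map to itself. The resulting automorphism of $\Lambda_\rho$ is multiplication by $\rho(g)$. By homotopy invariance, it acts as the identity on $H^*(\Omega B;\Lambda_\rho)$. So this group vanishes. The spectral sequences of the two fibrations above give the vanishing for $LB$ and then for $\cL$.
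\end{proof}

\section{Floer complexes over the loop space}\label{sec:floer}
In this section $M$ satisfies Assumption \ref{assm}, the base $B$ is a smooth simply connected manifold, and $P\to B$ is smooth. Fix a $G$-connection on $P$. Its coupling form $\tw\in\Omega^2(P)$ is closed and restricts to $\omega$ on each fiber \cite[Chapter 6]{MS17}. Our coefficients lie in the algebraically closed field
\[
\Lambda=\Big\{\sum_i a_iT^{e_i}\ :\ a_i\in\C,\ e_i\in\R,\ e_i\to\infty\Big\}.
\]
The analysis is that of Hamiltonian Floer theory with parameters \cite{HS95,PSS96,MS12}. We describe the moduli spaces, and check that it applies to them.

\subsection{Twisted complexes}
Let $\cS$ be a semisimplicial set. For a $k$-simplex $\sigma$, write $v_0,\dots,v_k$ for its vertices, $\partial_i\sigma$ for its faces, and $\sigma[i,j]$ for the simplex spanned by $v_i,\dots,v_j$.

\begin{defn}\label{defn:twisted}
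A \emph{twisted complex} $\cF$ on $\cS$ assigns a finite-dimensional $\Z/2$-graded $\Lambda$-vector space $\cF_v$ to each vertex. To each $k$-simplex it assigns a map $\mu_\sigma:\cF_{v_k}\to\cF_{v_0}$ of parity $1-k$. We require that
\begin{equation}\label{eqn:MC}
\sum_{i=1}^{k-1}(-1)^i\mu_{\partial_i\sigma}=\sum_{i=0}^k(-1)^i\mu_{\sigma[0,i]}\,\mu_{\sigma[i,k]},
\end{equation}
and that the chain maps assigned to edges are quasi-isomorphisms.
\end{defn}

The cases $k\le2$ of \eqref{eqn:MC} show that the groups $H^*(\cF_v,\mu_v)$ form a local system $\cH$ on $\cS$. The \emph{total complex} consists of the functions $c$ with $c(\sigma)\in\cF_{v_0(\sigma)}$. Its differential is
\[
(Dc)(\sigma)=\sum_{i=1}^k\pm\, c(\partial_i\sigma)+\sum_{i=0}^k\pm\,\mu_{\sigma[0,i]}\,c(\sigma[i,k]),
\]
with the usual signs \cite{Igu11}. Cup product makes it a right dg module over the simplicial cochains of $\cS$. Filtering by the dimension of simplices gives a spectral sequence of $H^*(\cS)$-modules with
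\begin{equation}\label{eqn:SS}
E_2=H^*(\cS;\cH).
\end{equation}
It is natural under restriction to semisimplicial subsets. We will use only its finite pages, so convergence plays no role.

If $\Lambda_\rho$ is a rank one local system, we define $\cF\otimes\Lambda_\rho$ by tensoring each $\mu_\sigma$ with parallel transport from $v_k$ to $v_0$ inside $\sigma$. This is again a twisted complex, with local system $\cH\otimes\Lambda_\rho$.

From now on $\cS$ is the smooth singular complex of $\cL$. A $k$-simplex is a smooth map $z:\Delta^k\to\CP^N\subset\CP^\infty$, for some $N$, together with a smooth map $\gamma:z^*S^\infty\to B$. By smooth approximation, $\cS$ is weakly equivalent to $\cL$. We write
\[
\cS''\subset\cS'\subset\cS
\]
for the subsets corresponding to \eqref{eqn:sub}.

\subsection{Equivariant moduli spaces}
Consider a Riemann surface $C$ mapping to $B$, and let $Q\to C$ be the pullback of $P$. A \emph{Floer datum} consists of a one-form $K$ on $Q$ which vanishes on vertical vectors, and a compatible almost complex structure $J$ on the vertical tangent bundle. The closed form $\tw-dK$ defines a Hamiltonian connection on $Q$. We consider sections $u$ whose covariant derivative satisfies
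\begin{equation}\label{eqn:floer}
(\nabla u)^{0,1}=0.
\end{equation}
For a solution, the energy is
\begin{equation}\label{eqn:energy}
\tfrac12\int_C|\nabla u|^2=\int_Cu^*(\tw-dK)+\int_Cu^*R,
\end{equation}
where $R$ is the curvature term of the connection \cite[Chapter 8]{MS12}.

\subsubsection{Vertices}
Let $v=(z,\gamma)$ be a vertex. On the cylinder $\R\times S_z$, choose an $\R$-invariant Floer datum whose holonomy is nondegenerate, and which is regular in the sense of \cite{HS95}. Let $\cF_v$ be generated by the orientation lines of the horizontal sections of $\gamma^*P\to S_z$, in all free homotopy classes. Let $\mu_v$ count the solutions of \eqref{eqn:floer} that are rigid modulo translation, each with weight
\begin{equation}\label{eqn:weight}
\pm\,T^{\int u^*\tw}.
\end{equation}
Since $G$ is connected, $\gamma^*P$ has a Hamiltonian trivialization. It identifies $\cF_v$, after rescaling the generators, with an ordinary Hamiltonian Floer complex of $M$. The noncontractible orbits form an acyclic summand. The choices at different vertices are unrelated, and no rotation invariance is imposed on them.

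\subsubsection{Higher simplices}
For $k\ge1$ we use Adams' family of paths in $\Delta^k$ \cite{Ada56}. It consists of smooth paths $\ell:\R\to\Delta^k$ from the first vertex to the last, constant near $\pm\infty$ and taken up to translation. Its parameter space is the cube $[0,\infty]^{k-1}$. Where the $i$th coordinate is $0$, it agrees with the family for the $i$th face. As the $i$th coordinate tends to $\infty$, the path pauses at the $i$th vertex for an increasing time, and breaks into two paths.

Let $\sigma=(z,\gamma)$ be a $k$-simplex. A path $\ell$ gives a circle bundle
\[
C_\ell=(z\circ\ell)^*S^\infty\longrightarrow\R,
\]
and $\gamma$ maps $C_\ell$ to $B$. The standard connection on $S^\infty\to\CP^\infty$ identifies $C_\ell$ with $\R\times S^1$, uniquely up to a rotation. So $C_\ell$ has a canonical complex structure. Over an interval $I$ on which $\ell$ rests at a vertex $v$, the surface and its fibration are canonically those of the cylinder attached to $v$, restricted to $I$.

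We thus have a family of Hamiltonian fibrations over cylinders. Its boundary faces are the families for $\partial_i\sigma$, and the broken families for $(\sigma[0,i],\sigma[i,k])$, where $0<i<k$. Choose Floer data on these families by induction on $k$. They agree with the vertex data on the ends, and asymptotically on the long necks, and they extend the data already chosen on the boundary faces. Such extensions exist, because the space of Floer data is contractible; compare \cite[\S9]{Sei08}.

Let $\mu_\sigma$ count the rigid pairs $(\ell,u)$, where $u$ solves \eqref{eqn:floer} on $C_\ell$, with the weights \eqref{eqn:weight}.

\begin{prop}\label{prop:floer}
For generic choices, the maps $\mu_\sigma$ define a twisted complex $\cF$ on $\cS$.
\end{prop}

\begin{proof}
\emph{Energy.} Fix $\sigma$ and the asymptotic orbits. The integral of $u^*dK$ depends only on these orbits. The curvature vanishes for the vertex data, and its integral is uniformly bounded over the family. By \eqref{eqn:energy}, the energy differs from $\int u^*\tw$ by a bounded amount. So Gromov--Floer compactness applies whenever $\int u^*\tw$ is bounded above, and this integral is bounded below. Since $\tw$ is a closed form on $P$, the integral is constant in families with fixed asymptotics, and it is additive under breaking.

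\emph{Transversality.} For $k\ge1$ the datum can be perturbed depending on the path and on the point of the cylinder. The usual argument therefore makes the parametrized moduli spaces regular. It does the same for solutions with trees of simple vertical spheres attached.

\emph{Bubbling.} Consider a limit of solutions in a moduli space of dimension $d\le1$, and suppose that it contains a sphere. Replace multiply covered spheres by their underlying simple spheres, and discard repetitions. By Assumption \ref{assm}, every nonconstant sphere has $c_1\ge0$, so this does not increase the index. Attaching a simple sphere of class $A$ to a solution changes the expected dimension by $2c_1(A)-2$, whereas gluing it in changes the dimension by $2c_1(A)$. The simplified configuration therefore lies in a regular moduli space of dimension at most $d-2<0$, which is impossible. This count does not depend on $k$. Spheres attached to a stationary cylinder involve only the vertex data. They are excluded as in \cite{HS95}, because for generic vertex data the spheres with $c_1\le1$ miss the periodic orbits.

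\emph{The relation.} It follows that the rigid counts define elements of $\Lambda$. The one-dimensional moduli spaces have three kinds of ends. The path can reach a face $\partial_i\sigma$ with $0<i<k$. The path can break at an intermediate vertex. A Floer trajectory can break off at $v_0$ or at $v_k$. With the usual coherent orientations, these give the left side of \eqref{eqn:MC}, the terms $0<i<k$ on the right, and the terms $i=0,k$, respectively.

Finally, let $\sigma$ be an edge. In a Hamiltonian trivialization over its cylinder, $\mu_\sigma$ is a continuation map. So it is a quasi-isomorphism.
\end{proof}

\subsection{Constant loops}
Let $E_j(P)$ denote the Serre spectral sequence of $P\to B$ with coefficients in $\Lambda$.

\begin{prop}\label{prop:pss}
For $j\ge2$, the spectral sequence of $\cF|_{\cS'}$ is isomorphic, as a spectral sequence of $\Lambda[t]$-modules, to
\[
\big(E_j(P)\otimes_\Lambda\Lambda[t],\ d_j\otimes1\big).
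\]
Under this isomorphism, restriction to $\cS''$ is restriction to $b_0\in B$. In particular, the spectral sequence of $\cF|_{\cS''}$ is $H^*(M;\Lambda)[t]$, with zero differentials.
\end{prop}

\begin{proof}
For a simplex of $\cS'$, the map $\gamma$ is constant on circles, and so descends to $\bar\gamma:\Delta^k\to B$. Choose Morse--Smale data on the fiber of $P$ at each vertex. Extend them inductively to vertical vector fields on $(\bar\gamma\circ\ell)^*P\to\R$ for the paths $\ell$ above. Counting continuation trajectories defines a twisted complex $\cF^{\mathrm{Morse}}$ on $\cS'$. From the second page on, its spectral sequence is the Serre spectral sequence of
\[
P\times\CP^\infty\longrightarrow B\times\CP^\infty,
\]
naturally under restriction \cite{Hut08,Igu11}. By the K\"unneth theorem, this is $E_j(P)\otimes\Lambda[t]$.

We compare $\cF$ with $\cF^{\mathrm{Morse}}$ by a parametrized PSS map. For a $k$-simplex $\sigma$ of $\cS'$, consider pairs $(\ell,s)$ with $s\in\R$, up to simultaneous translation. They form a $k$-dimensional family. Cap off the part of $C_\ell$ over $[s,\infty)$ by the disc bounded by its circle over $s$. This requires no parametrization of the circle. The map to $B$ extends over the disc as a constant, and we make it smooth by reparametrizing near the boundary of the disc.

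Choose consistent Floer data on these planes. Count the rigid configurations that consist of a Morse trajectory over $(-\infty,s]$ and a solution of \eqref{eqn:floer} on the plane, meeting at the center of the disc. With the weights \eqref{eqn:weight}, they give maps
\[
\Psi_\sigma:\cF_{v_k}\longrightarrow\cF^{\mathrm{Morse}}_{v_0}.
\]
The energy and bubbling arguments of Proposition \ref{prop:floer} apply again; a sphere bubbling at the center of the disc also has codimension two. An end of a one-dimensional moduli space is an inner face, or a breaking on the Morse side of $s$, or a breaking on the Floer side. Hence
\[
\sum_{i=1}^{k-1}\pm\Psi_{\partial_i\sigma}
+\sum_{i=0}^k\pm\mu^{\mathrm{Morse}}_{\sigma[0,i]}\Psi_{\sigma[i,k]}
+\sum_{i=0}^k\pm\Psi_{\sigma[0,i]}\,\mu_{\sigma[i,k]}=0.
\]
This says that
\[
(\Psi c)(\sigma)=\sum_{i=0}^k\pm\Psi_{\sigma[0,i]}\,c(\sigma[i,k])
\]
is a filtered chain map of total complexes. It is a map of right modules over the simplicial cochains, and it commutes with restriction. For a vertex $v$, the map $\Psi_v$ is the usual PSS map, which is a quasi-isomorphism \cite{PSS96}, \cite[Chapter 12]{MS12}. So $\Psi$ is an isomorphism on the first page, and hence on all later pages.
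\end{proof}

\section{Splitting over an arbitrary base}\label{sec:proof1}
We now combine the Floer spectral sequence with Lemma \ref{lem:local}.

\begin{proof}[Proof of Theorem \ref{thm:1}]
By Lemma \ref{lem:base}(3), it suffices to treat fibrations over closed manifolds. Since $BG$ is simply connected, such a fibration extends over a simply connected finite complex, obtained by attaching $2$-cells. Replace this complex by a regular open neighborhood in a Euclidean space. By Lemma \ref{lem:base}(1), we may therefore assume that $B$ is a smooth simply connected manifold of finite type and that $P$ is smooth.

Let $\cF$ be the twisted complex of Proposition \ref{prop:floer}, and $\cH$ its local system. By Proposition \ref{prop:pss}, the stalk of $\cH$ along $\cS''$ is $H=H^*(M;\Lambda)$. Decompose it into generalized eigenspaces for the abelian group $\pi_1(\cL)$:
\[
H=\bigoplus_\chi H_\chi.
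\]
Fix $\chi$, and consider $\cF\otimes\Lambda_{\chi^{-1}}$. Let $E_j$, $E_j'$ and $E_j''$ be its spectral sequences over $\cS$, $\cS'$ and $\cS''$, with $t$ inverted. They are still spectral sequences, because localization is exact. The space $B\times\CP^\infty$ is simply connected, so the twist is trivial over $\cS'$. Proposition \ref{prop:pss} then gives restriction maps
\[
E_j\longrightarrow E'_j=E_j(P)\otimes_\Lambda\Lambda[t^{\pm1}]\longrightarrow E''_j=H[t^{\pm1}].
\]

By \eqref{eqn:SS} and Lemma \ref{lem:local}, the composite $E_2\to E_2''$ is injective with image $H_\chi[t^{\pm1}]$. All differentials of $E''_j$ vanish. By induction on $j$, the map $E_j\to E_j''$ is injective and all differentials of $E_j$ vanish as well.

Let $\alpha\in H_\chi$, and let $\widetilde\alpha\in E_2$ be its preimage. The image of $\widetilde\alpha$ in $E'_2$ is a permanent cycle of the form
\[
\alpha+\sum_{k\ge1}\alpha_k\,t^{-k},\qquad \alpha_k\in H^{2k}(B)\otimes H,
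\]
where the sum is finite. The differentials of $E'_j$ preserve the power of $t$. So the coefficient $\alpha$ is itself a permanent cycle in $E_j(P)$.

Since $\chi$ was arbitrary, every element of $H^*(M;\Lambda)$ is a permanent cycle. The spectral sequence $E_j(P)$ is obtained from the rational one by extension of scalars. Hence $P$ is c-split.
\end{proof}

\begin{rem}\label{rem:virtual}
Assumption \ref{assm} is used only to exclude sphere bubbling in Propositions \ref{prop:floer} and \ref{prop:pss}. The proof above therefore gives Conjecture \ref{conj} for any $M$ for which these two propositions hold. We expect that virtual methods, such as those of \cite{Par16} or \cite{BX26}, establish them for all $M$. We have not carried this out.
\end{rem}

\begin{rem}
Characteristic zero enters through Theorem \ref{thm:goodwillie}, and it is necessary. For the universal $SO(3)$-bundle $S^2\to BS^1\to BSO(3)$, the restriction to the fiber is not surjective modulo $2$.
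\end{rem}

\section{Splitting for an arbitrary fiber}\label{sec:proof2}
In this section $M$ is any closed connected symplectic manifold.

\subsection{Sweeping out the base by spheres}
Let $\Omega^2B$ be the space of maps $(D^2,\partial D^2)\to(B,b_0)$, with the circle acting by rotation of the disc. Evaluation at the center defines a map
\[
e:\cY=S^\infty\times_{S^1}\Omega^2B\longrightarrow B.
\]

\begin{prop}\label{prop:sweep}
If $B$ is $2$-connected and of finite type, then $e^*:H^*(B)\to H^*(\cY)$ is injective.
\end{prop}

\begin{proof}
Restriction to the boundary of the disc gives a fibration
\[
\Omega^2B\longrightarrow\mathcal D=S^\infty\times_{S^1}\mathrm{Map}(D^2,B)\longrightarrow\cL.
\]
Its restriction to $\CP^\infty\subset\cL$ is $\cY$. Evaluation at the center identifies $\mathcal D$ with $B\times\CP^\infty$ up to homotopy. So $H^*(\mathcal D)=H^*(B)[t]$, and $e^*$ is the restriction from $\mathcal D$ to $\cY$.

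Let $E_j$ and $\overline E_j$ be the Serre spectral sequences of $\mathcal D\to\cL$ and $\cY\to\CP^\infty$. The space $\cL$ is simply connected, since $\pi_2(B)=0$. By Theorem \ref{thm:goodwillie}, the map
\begin{equation}\label{eqn:compare}
E_j[t^{-1}]\longrightarrow\overline E_j[t^{-1}]
\end{equation}
is an isomorphism for $j=2$, and hence for every finite $j$.

Let $0\ne\theta\in H^r(B)$. The classes $t^m\theta\in H^*(\mathcal D)$ are all nonzero. Let $p_m$ be the filtration degree of $t^m\theta$. Then $p_{m+1}\ge p_m+2$ and $p_m\le r+2m$, so $p_m-2m$ is eventually constant. Choose $m$ in this stable range. The leading term $\zeta\in E_\infty^{p,q}$ of $t^m\theta$ then satisfies $t^k\zeta\neq0$ for all $k\geq0$.

Fix $j>p+q+1$, so that $E_j^{p,q}=E_\infty^{p,q}$ and $\overline E_j^{p,q}=\overline E_\infty^{p,q}$. The element $t^k\zeta$ is nonzero in $E_j$, because it is a permanent cycle with nonzero class in $E_\infty$. By \eqref{eqn:compare}, the image of $\zeta$ in $\overline E_\infty^{p,q}$ is nonzero. Thus $t^me^*\theta\ne0$, and so $e^*\theta\ne0$.
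\end{proof}

\begin{rem}
The proposition fails for $B=S^2$. On each component of $\cY$, the generator of $H^2(S^2)$ pulls back to a rational multiple of $t$, and one checks that this multiple is zero in cohomology. This is the reason for using cylinders in Section \ref{sec:floer}.
\end{rem}

\subsection{Families of spheres}
We use parametrized Gromov--Witten invariants \cite{LO08}, which rest on the virtual classes of \cite{FO99}, in the following form. Let $X\to Y$ be a bundle of closed symplectic manifolds over a closed oriented manifold. Let $\mathcal A\subset H_2(X_y;\Z)$ be a monodromy invariant set of classes with a common area and a common Chern number. The two-pointed genus zero stable maps into the fibers, with class in $\mathcal A$, have a rational virtual fundamental class. Its image in $X\times_YX$ is Poincar\'e dual to a class
\begin{equation}\label{eqn:GW}
\mathrm{GW}\in H^*(X\times_YX).
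\end{equation}
The restriction of $\mathrm{GW}$ to $X_y\times X_y$ is Poincar\'e dual to the ordinary two-point class
\[
\sum_{A\in\mathcal A}\mathrm{ev}_*[\overline{\mathcal M}_{0,2}(X_y,A)]^{\mathrm{vir}}.
\]

\begin{prop}\label{prop:spheres}
Let $\xi$ be a complex line bundle on a closed connected oriented manifold $Y$. Let $\mathcal C=\mathbb P(\xi\oplus\C)$, with sections $Y_0$ and $Y_\infty$. Let $X\to\mathcal C$ be a Hamiltonian fibration with fiber $M$, which is trivial over $Y_\infty$ and over one sphere $\mathcal C_{y}$. Then $X|_{Y_0}$ is c-split.
\end{prop}

\begin{proof}
We may assume that $X$ is smooth. Choose a $G$-connection which is the product connection over $\mathcal C_y$, and let $\tw$ be its coupling form. Adding a large multiple of a rotation invariant area form on the spheres makes $X\to Y$ a bundle of closed symplectic manifolds. Its fiber over $y$ is the product $S^2\times M$.

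Let $\mathcal A$ be the set of classes that have degree one over the sphere, and on which both $\tw$ and the vertical first Chern class vanish. This set is monodromy invariant. For a product almost complex structure on $S^2\times M$, the only curves in these classes are the constant sections, and they are regular. So the two-point class of this fiber is $[S^2\times S^2\times\Delta_M]$.

Restrict the class \eqref{eqn:GW} to
\[
X|_{Y_\infty}\times_YX|_{Y_0}\cong M\times X|_{Y_0}.
\]
We obtain a class $\Gamma$ whose restriction to $M\times M$ is the class of the diagonal. Choose a basis $a_i$ of $H^*(M)$, and write $\Gamma=\sum_ia_i\otimes\Gamma_i$ with $\Gamma_i\in H^*(X|_{Y_0})$. Up to sign, the restrictions of the $\Gamma_i$ to the fiber are the Poincar\'e dual basis of $H^*(M)$. So the restriction to the fiber is surjective.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}
Suppose first that $B$ is $2$-connected and of finite type. Let $f:Y\to\cY$ be a map from a closed connected oriented manifold. It determines a line bundle $\xi\to Y$, and a map from the disc bundle of $\xi$ to $B$ which sends the boundary to $b_0$. Collapsing each boundary circle gives a map
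\[
g:\mathbb P(\xi\oplus\C)\longrightarrow B.
\]
It is constant on $Y_\infty$ and equals $e\circ f$ on $Y_0$. Its restriction to each sphere is null-homotopic, since $\pi_2(B)=0$. By Proposition \ref{prop:spheres}, the fibration $f^*e^*P$ is c-split. The space $\cY$ is connected, so Lemma \ref{lem:base}(3) shows that $e^*P$ is c-split. By Proposition \ref{prop:sweep} and Lemma \ref{lem:base}(2), so is $P$.

Now let $B\to BG$ be any classifying map which is zero on $H_2(-;\Q)$. This hypothesis is inherited by pullbacks. By Lemma \ref{lem:base}(3), we may assume that $B$ is a finite complex. Attach finitely many $2$-cells and $3$-cells to factor the classifying map as
\[
B\longrightarrow B_1\longrightarrow BG,
\]
where $B_1$ is a finite simply connected complex and $\pi=\pi_2(B_1)$ injects into $\pi_2(BG)$. By the Hurewicz theorem, $H_2(B;\Q)\to H_2(B_1;\Q)$ is zero.

Let $B_2\to B_1$ be the $2$-connected cover, which has finite type, and let $B'\to B$ be its pullback. This is a principal $K(\pi,1)$-fibration. The rational cohomology of its fiber is an exterior algebra on $\mathrm{Hom}(\pi,\Q)=H^2(B_1)$. The transgression of these generators is the map $H^2(B_1)\to H^2(B)$, which is zero. So $H^*(B)\to H^*(B')$ is injective.

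The pullback of $P$ to $B'$ is pulled back from $B_2$, and is therefore c-split by the first paragraph. By Lemma \ref{lem:base}(2), $P$ is c-split. The last assertion of the theorem follows from $H_2(BG;\Q)=\pi_1(G)\otimes\Q$. \qed

\begin{thebibliography}{GMP23}

\bibitem[AMS21]{AMS21} M. Abouzaid, M. McLean and I. Smith, \emph{Complex cobordism, Hamiltonian loops and global Kuranishi charts}, arXiv:2110.14320.

\bibitem[Ada56]{Ada56} J. F. Adams, \emph{On the cobar construction}, Proc. Nat. Acad. Sci. U.S.A. 42 (1956).

\bibitem[ACF16]{ACF16} P. Albers, K. Cieliebak and U. Frauenfelder, \emph{Symplectic Tate homology}, Proc. Lond. Math. Soc. 112 (2016).

\bibitem[BPX24]{BPX24} S. Bai, D. Pomerleano and G. Xu, \emph{Cohomological splitting over rationally connected bases}, arXiv:2406.00931.

\bibitem[BX26]{BX26} S. Bai and G. Xu, \emph{Integral Hamiltonian Floer theory: Foundations}, arXiv:2606.15847.

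\bibitem[Bla56]{Bla56} A. Blanchard, \emph{Sur les vari\'et\'es analytiques complexes}, Ann. Sci. \'Ecole Norm. Sup. 73 (1956).

\bibitem[BO17]{BO17} F. Bourgeois and A. Oancea, \emph{$S^1$-equivariant symplectic homology and linearized contact homology}, Int. Math. Res. Not. (2017).

\bibitem[BMO11]{BMO11} A. Braverman, D. Maulik and A. Okounkov, \emph{Quantum cohomology of the Springer resolution}, Adv. Math. 227 (2011).

\bibitem[FO99]{FO99} K. Fukaya and K. Ono, \emph{Arnold conjecture and Gromov--Witten invariant}, Topology 38 (1999).

\bibitem[GMP23]{GMP23} E. Gonz\'alez, C. Y. Mak and D. Pomerleano, \emph{Affine nil-Hecke algebras and quantum cohomology}, Adv. Math. 415 (2023).

\bibitem[Goo85]{Goo85} T. Goodwillie, \emph{Cyclic homology, derivations, and the free loopspace}, Topology 24 (1985).

\bibitem[HS95]{HS95} H. Hofer and D. Salamon, \emph{Floer homology and Novikov rings}, The Floer memorial volume, Birkh\"auser, 1995.

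\bibitem[Hut08]{Hut08} M. Hutchings, \emph{Floer homology of families I}, Algebr. Geom. Topol. 8 (2008).

\bibitem[Igu11]{Igu11} K. Igusa, \emph{Twisting cochains and higher torsion}, J. Homotopy Relat. Struct. 6 (2011).

\bibitem[K\k{e}d04]{Ked04} J. K\k{e}dra, \emph{Restrictions on symplectic fibrations}, Differential Geom. Appl. 21 (2004).

\bibitem[Kir84]{Kir84} F. Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press, 1984.

\bibitem[LM03]{LM03} F. Lalonde and D. McDuff, \emph{Symplectic structures on fiber bundles}, Topology 42 (2003).

\bibitem[LMP99]{LMP99} F. Lalonde, D. McDuff and L. Polterovich, \emph{Topological rigidity of Hamiltonian loops and quantum homology}, Invent. Math. 135 (1999).

\bibitem[LO08]{LO08} H. V. L\^e and K. Ono, \emph{Parameterized Gromov--Witten invariants and topology of symplectomorphism groups}, Adv. Stud. Pure Math. 52 (2008).

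\bibitem[Lee23]{Lee23} J. H. Lee, \emph{Flat endomorphisms for mod $p$ equivariant quantum connections from quantum Steenrod operations}, arXiv preprint, 2023.

\bibitem[McD00]{McD00} D. McDuff, \emph{Quantum homology of fibrations over $S^2$}, Internat. J. Math. 11 (2000).

\bibitem[MS12]{MS12} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem[MS17]{MS17} D. McDuff and D. Salamon, \emph{Introduction to symplectic topology}, 3rd ed., Oxford University Press, 2017.

\bibitem[Par16]{Par16} J. Pardon, \emph{An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves}, Geom. Topol. 20 (2016).

\bibitem[PSS96]{PSS96} S. Piunikhin, D. Salamon and M. Schwarz, \emph{Symplectic Floer--Donaldson theory and quantum cohomology}, Contact and symplectic geometry, Cambridge University Press, 1996.

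\bibitem[Sav08]{Sav08} Y. Savelyev, \emph{Quantum characteristic classes and the Hofer metric}, Geom. Topol. 12 (2008).

\bibitem[Sei97]{Sei97} P. Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).

\bibitem[Sei08]{Sei08} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem[SW22]{SW22} P. Seidel and N. Wilkins, \emph{Covariant constancy of quantum Steenrod operations}, J. Fixed Point Theory Appl. 24 (2022).

\bibitem[Tel14]{Tel14} C. Teleman, \emph{Gauge theory and mirror symmetry}, Proceedings of the ICM, Seoul, 2014.

\bibitem[Zha19]{Zha19} J. Zhao, \emph{Periodic symplectic cohomologies}, J. Symplectic Geom. 17 (2019).

\end{thebibliography}

\end{document}
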